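# Mixing of all orders for the Farey spacing map and other horocycle sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Boca–Cobeli–Zaharescu (BCZ) map generates the spacings between Farey fractions. It is known to be weakly mixing, and whether it is mixing has been left open. We prove that it is mixing of all orders. The same holds for the horocycle section attached to any ergodic $SL_2(\mathbb R)$-invariant planar point process of finite intensity. This covers the gaps of $\sqrt n$ modulo one and the slopes of saddle connections on translation surfaces. For the BCZ map, correlations of Lipschitz functions decay at least as fast as $\exp(-c\sqrt{\log n})$, and the covariance of distant spacings tends to zero although a single spacing has infinite variance. The proofs bound a correlation at fixed index by the power spectrum of an auxiliary sequence of levels, which is then studied through its counting function.

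## 1. Introduction

An ordered sequence of levels can be probed at a fixed distance or at a fixed difference of indices. For many sequences of arithmetic origin, the first kind of statistics is governed by a horocycle flow, whose mixing properties are classical. The second kind is governed by a first return map of that flow and is much less understood. This paper establishes mixing for these return maps.

We first recall the Farey problem (Section 1.1), then define the general model and review what is known (Section 1.2). An elementary example (Section 1.3) shows why mixing of the flow does not decide the question.

### 1.1 Spacings between Farey fractions

Let $\gamma_1<\gamma_2<\cdots$ be the Farey fractions of order $Q$, with denominators $q_j$. Boca, Cobeli and Zaharescu [3] observed that the pairs $(q_j/Q,q_{j+1}/Q)$ form an orbit of the map

$$T(a,b)=\big(b,\ \kappa(a,b)\,b-a\big),\qquad \kappa(a,b)=\Big\lfloor\frac{1+a}{b}\Big\rfloor. \tag{1.1}$$

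It acts on the triangle $\Omega=\{0<a,b\le1,\ a+b>1\}$ and preserves the probability measure $dm=2\,da\,db$. As $Q\to\infty$, these orbits equidistribute with respect to $m$.

The rescaled spacing $Q^2(\gamma_{j+1}-\gamma_j)$ is the value of $R(a,b)=1/(ab)$, and $\kappa$ gives the *index* $(q_j+q_{j+2})/q_{j+1}$. The limiting joint law of Farey spacings [4] is therefore that of the stationary sequence $R\circ T^j$.

### 1.2 Horocycle sections: Definition and earlier results

**Definition 1.1.** A *Siegel system* consists of an ergodic measure-preserving Borel action of $SL_2(\mathbb R)$ on a standard probability space $(X,\mu)$ and a measurable family of locally finite sets $V(x)\subset\mathbb R^2$ not containing the origin. We require that $V(gx)=gV(x)$, and that the mean number of points in the unit disc be positive and finite. Put

$$h_s=\begin{pmatrix}1&0\\-s&1\end{pmatrix},\qquad \Omega=\{x:\ (a,0)\in V(x)\text{ for some }0<a\le1\}.$$

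The *section map* $T$ is the first return map of $h_s$ to $\Omega$. We write $m$ for the invariant probability measure induced on $\Omega$ by $\mu$ (see Section 3.1), and $\langle\cdot\rangle$ for averages with respect to $m$. ■

This setting goes back to Veech [5]. It includes the following examples.

(i) Primitive vectors of a Haar-random unimodular lattice. Athreya and Cheung [6] showed that the section map is Eq. (1.1), with return time $R$. The point $(a,b)$ corresponds to the lattice $\mathbb Z(a,0)+\mathbb Z(b,1/a)$.

(ii) Random affine lattices. The return times give the limiting gaps of $\sqrt n$ modulo one [7].

(iii) Holonomies of saddle connections, for any ergodic $SL_2(\mathbb R)$-invariant probability measure on a stratum of translation surfaces [5, 8].

Boca and Zaharescu [9] asked for the ergodic properties of the BCZ map. Ergodicity and zero entropy were proved in Ref. [6]. Cheung and Quas [10] proved weak mixing and recorded mixing and rigidity as open questions. Artiles [11] extended weak mixing to lattice surfaces. To our knowledge, these are the strongest mixing results available.

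On the arithmetic side, Boca, Gologan and Zaharescu [12] proved that the limiting correlation of Farey indices at lag $n$ is $A(n)=\langle\kappa\cdot\kappa\circ T^n\rangle$, and obtained the bound $A(n)=O(1+\log n)$.

### 1.3 Spectra with alternating spacings: Fixed distance vs fixed index

Take independent spacings that are alternately uniform on $(0,1)$ and on $(1,2)$, with a random initial parity.

*Fixed distance.*—By the renewal theorem, the associated stationary point process is mixing under translations.

*Fixed index.*—The function $\operatorname{sgn}(s_0-1)$ of the initial spacing $s_0$ changes sign under the shift of indices. The spacing sequence is not even weakly mixing.

*Conclusion.*—Statistics at fixed index depend on the exact number of intervening levels. Riser, Osipov and Kanzieper [1] turned this dependence into a method. After pinning one level, they expressed the power spectrum of ordered levels through an integral of the generating function of the counting function, evaluated on the unit circle. Spacing covariances of random matrices are studied along these lines in Ref. [2]. A similar integral arises here for an auxiliary spectrum that appears when the section is narrowed.

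## 2. Main results and discussion

**Definition 2.1.** The map $T$ is *mixing of order $k$* if, for all bounded measurable $f_0,\dots,f_k$,

$$\Big\langle\prod_{i=0}^k f_i\circ T^{n_i}\Big\rangle\longrightarrow\prod_{i=0}^k\langle f_i\rangle$$

whenever $0=n_0<\dots<n_k$ and $\min_i(n_{i+1}-n_i)\to\infty$. Order one is ordinary mixing. ■

**Definition 2.2.** For $x\in\Omega$, let $a_j$ be the length of the shortest vector of $V(T^jx)$ on the positive horizontal axis. The *exit levels* are $e_j=1-a_j^2$. Their counting function and their normalized spacings in a window $[0,\epsilon]$ are

$$\mathcal N_n(\eta)=\#\{1\le j\le n:\ e_j<\eta\},\qquad w_\ell=\frac1\epsilon\,\big|\{\eta\in[0,\epsilon]:\ \mathcal N_n(\eta)=\ell\}\big|.$$

The *power spectrum* of these spacings is

$$S_{n,\epsilon}(\omega)=\Big\langle\Big|\sum_\ell w_\ell z^\ell\Big|^2\Big\rangle,\qquad z=e^{i\omega}.\qquad■$$

If the section is narrowed to $a^2\le1-\eta$, the $j$-th visit to it is lost exactly when $\eta$ exceeds $e_j$. The identity behind Theorem 2.4 and Lemma 5.3 of Ref. [1] takes here the form

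$$\sum_\ell w_\ell z^\ell=\frac1\epsilon\int_0^\epsilon z^{\mathcal N_n(\eta)}\,d\eta. \tag{2.1}$$

Hence the Fourier coefficients of $S_{n,\epsilon}$ form a probability distribution on $\mathbb Z$:

$$\widehat S_{n,\epsilon}(h)=\Big\langle\sum_\ell w_\ell w_{\ell+h}\Big\rangle=\frac1{\epsilon^2}\int_0^\epsilon\!\!\int_0^\epsilon m\big(\mathcal N_n(\eta')-\mathcal N_n(\eta)=h\big)\,d\eta\,d\eta'. \tag{2.2}$$

For real $f$ we put $\Gamma_f(h)=\langle f\cdot f\circ T^h\rangle=\int e^{ih\omega}d\nu_f(\omega)$, where $\nu_f$ is the spectral measure.

### 2.1 Main results

**First (main) result.**—No assumption beyond Definition 1.1 is needed for mixing.

**Theorem 2.3 (Mixing of all orders).** *The section map of every Siegel system is mixing of all orders. In particular, the BCZ map is mixing of all orders and is not rigid.*

The proof is given in Section 3.3.

**Second result.**—The remaining theorems concern the BCZ map. Let $\|f\|_{\rm Lip}$ be the sum of the supremum norm and the Lipschitz constant of a real function on the triangle. The letters $c,C$ denote positive absolute constants that may change from line to line.

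**Theorem 2.4 (Master inequality).** *There is $c_1\in(0,1/4)$ with the following property. If $\|f\|_{\rm Lip},\|g\|_{\rm Lip}\le1$, $\epsilon\le1/2$ and $1\le n\epsilon\le2n^{c_1}$, then*

$$\langle g\cdot f\circ T^n\rangle^2\le\int S_{n,\epsilon}(\omega)\,d\nu_f(\omega)+\frac C{n\epsilon}. \tag{2.3}$$

The proof is given in Section 4.1.

**Third result.**—Estimating the power spectrum in Eq. (2.3) produces a rate.

**Theorem 2.5 (Rate of mixing).** *For Lipschitz $f,g$ and all $n\ge1$,*

$$\big|\langle g\cdot f\circ T^n\rangle-\langle g\rangle\langle f\rangle\big|\le C\,\|f\|_{\rm Lip}\|g\|_{\rm Lip}\;e^{-c\sqrt{\log n}}.$$

The proof is given in Section 4.3.

**Fourth result.**—The spacing $R$ and the index $\kappa$ have means $\pi^2/3$ and $3$. Neither is square integrable, so mixing alone does not control their correlations.

**Theorem 2.6 (Distant spacings and indices).** *As $n\to\infty$,*

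$$\langle R\cdot R\circ T^n\rangle\to\frac{\pi^4}{9},\qquad A(n)\to9 .$$

The proof is given in Section 5.2.

### 2.2 Discussion

Theorem 2.3 answers both questions left open in Ref. [10]. In each example of Section 1.2, any finite number of limiting gaps become independent as their indices move apart.

Besides Eq. (2.1), we use several earlier ideas.

- The self-similarity of the BCZ map was noted in Ref. [6]. Cheung and Quas [10] used it, with a count of lost visits, to exclude eigenfunctions. Our weak mixing step follows their argument.
- Averaging along short geodesic arcs, with an induction on the order of mixing, is Marcus's method for horocycle flows [13].
- Gaining a fixed factor at each of many scales is familiar from quantitative weak mixing [14].

For a flow, Marcus's averaging produces an ordinary ergodic integral. For a section, it produces an ergodic sum with the irregular weights $w_\ell$. The new work is the control of these weights, in Propositions 3.4 and 4.3.

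We do not claim that the rate in Theorem 2.5 is optimal. We prove neither polynomial decay nor absolute continuity of the spectrum.

## 3. Exit levels of a general section

In this Section, we work with an arbitrary Siegel system and prove Theorem 2.3.

### 3.1 The pinned measure and its symmetries

Remove from $V(x)$ every vector that is not the shortest on its ray. This changes neither $\Omega$ nor $T$. The intensity measure is $SL_2(\mathbb R)$-invariant, so it equals $\varrho\,dv$ for some $0<\varrho<\infty$.

For $v=(a,y)$ with $a>0$, we call $\sigma=y/a$ the slope and put

$$k_v=\begin{pmatrix}a&0\\y&1/a\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}.$$

The matrices $k_v$ form a group. It acts simply transitively on the half-plane $a>0$ and preserves area. By uniqueness of Haar measure, there is a probability measure $\mu^0$ on $X^0=\{\xi:(1,0)\in V(\xi)\}$ such that, for $F\ge0$,

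$$\int\sum_{v\in V(x),\,a>0}F(v,k_v^{-1}x)\,d\mu(x)=\varrho\iint F(v,\xi)\,dv\,d\mu^0(\xi). \tag{3.1}$$

Identify $\Omega$ with $(0,1]\times X^0$ through $(a,\xi)\mapsto k_{(a,0)}\xi$. Since $h_\sigma k_v=k_{(a,0)}$ and $dv=a\,da\,d\sigma$, Eq. (3.1) shows that the visits of the flow to $\Omega$ have intensity $\varrho/2$ and Palm measure

$$dm=2a\,da\;d\mu^0(\xi). \tag{3.2}$$

The flow $h_s$ is ergodic by Moore's theorem [15]. By standard Palm theory [16], $T$ is an invertible ergodic transformation of $(\Omega,m)$ with mean return time $\Delta=2/\varrho$.

The visit times $0=\sigma_0<\sigma_1<\cdots$ are the nonnegative slopes of the vectors of $V(x)$ with abscissa in $(0,1]$, and the $a_j$ are the corresponding abscissae. By Eq. (3.2), each $e_j$ is uniform on $[0,1)$. In particular, $\langle\mathcal N_n(\eta)\rangle=n\eta$.

**Lemma 3.1 (Symmetries).**

*(i) The measure $\mu^0$ is invariant under every $u_r$.*

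*(ii) Let $T_\lambda$ be the map induced by $T$ on $\Omega_\lambda=\{a_0\le\lambda\}$, and let $\phi_\lambda(a,\xi)=(a/\lambda,\xi)$. Then $T\phi_\lambda=\phi_\lambda T_\lambda$ on $\Omega_\lambda$, and $m(\phi_\lambda^{-1}E)=\lambda^2m(E)$.*

*(iii) For $\mu^0$-almost every $\xi$ and every $\lambda>0$,*

$$\#\{v\in V(\xi):\ 0<a\le\lambda,\ 0<\sigma\le L\}\sim\tfrac12\varrho\lambda^2L\qquad(L\to\infty). \tag{3.3}$$

*Proof.* (i) For $v$ in the positive quadrant, $k_{u_1v}^{-1}u_1k_v=u_{r(v)}$ with $r(v)=1/(a(a+y))$. Take a bounded set $B$ in that quadrant and $E\subset X^0$. Apply Eq. (3.1) to $F=1_{u_1B}\otimes1_E$ and substitute $u_1x$ for $x$. This gives

$$|B|\,\mu^0(E)=\int_B\mu^0\big(u_{r(v)}^{-1}E\big)\,dv .$$

Letting $E$ run over a countable generating algebra, we see that $u_r$ preserves $\mu^0$ for almost every $r>0$. The values of $r$ with this property form a group, which must be $\mathbb R$.

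(ii) The map $\phi_\lambda$ is the action of $\operatorname{diag}(1/\lambda,\lambda)$. It preserves the order of slopes and takes the strip $0<a\le\lambda$ onto $0<a\le1$. The statement about $m$ follows from Eq. (3.2).

(iii) By Birkhoff's theorem for the flow, Eq. (3.3) holds $\mu$-almost surely for rational $\lambda$, and by monotonicity for all $\lambda$. This property is invariant under every $k_v$, so Eq. (3.1) transfers it to $\mu^0$. □

**Lemma 3.2 (Shift of indices).** *Let $|f_i|\le1$, $0=n_0<\dots<n_k=n$, $0<\eta<1$ and $\lambda^2=1-\eta$. Then*

$$\Big|\Big\langle\prod_if_i(T^{n_i}x)\Big\rangle-\Big\langle\prod_if_i\big(T^{n_i+\mathcal N_{n_i}(\eta)}x\big)\Big\rangle\Big|\le(2k+4)\eta\sqrt n+\sum_i\|f_i\circ\phi_\lambda-f_i\|_{L^1(\Omega_\lambda)}.$$

*The last sum tends to zero as $\eta\to0$.*

*Proof.* By Lemma 3.1(ii), the first average multiplied by $\lambda^2$ equals $\int_{\Omega_\lambda}\prod_if_i(\phi_\lambda T_\lambda^{n_i}x)\,dm$. Since $T_\lambda$ preserves $m$ on $\Omega_\lambda$, deleting $\phi_\lambda$ costs at most the displayed sum.

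Suppose that $\mathcal N_n(\eta)\le\sqrt n$, and that $e_j\ge\eta$ whenever $n_i<j\le n_i+\sqrt n$ for some $i\ge1$. Then $T_\lambda^{n_i}x=T^{n_i+\mathcal N_{n_i}(\eta)}x$ for all $i$. These conditions fail with probability at most $(k+1)\eta\sqrt n$. Removing the factor $\lambda^2$ and extending the integral to $\Omega$ costs at most $2\eta$.

The last assertion follows from Eq. (3.2) and the continuity of dilations in $L^1$. □

### 3.2 Pair correlations of exit levels

We now show that, after a small fraction of them is discarded, the exit levels have at most Poissonian pair correlations. No second moment of $V$ is required.

**Lemma 3.3.** *Let $0<\gamma<1/10$. There are $\epsilon_0,K_0>0$ and a set $G\subset X^0$ with $\mu^0(G)\ge1-\gamma$ such that:*

*(i) for $\xi\in G$ and all $j\ge1$, the $j$-th smallest positive slope among the vectors of $V(\xi)$ with $0<a\le1$ is at most $(1+\gamma)\Delta j+K_0$;*

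*(ii) for all $L>0$ and all intervals $B\subset[1-\epsilon_0,1+\epsilon_0]$,*

$$\int_G\#\big(V(\xi)\cap(B\times(0,L])\big)\,d\mu^0\le(1+\gamma)^4\varrho\,|B|\,L .$$

*Proof.* By Eq. (3.3), the measures $Y^{-1}\sum_v\delta_{(a,y/Y)}$ almost surely converge vaguely to $\varrho\,dv$ on the positive quadrant. Hence, for large $K_0$ and $Y_0$, there is a set of measure at least $1-\gamma/2$ on which (i) holds and

$$\#\big(V(\xi)\cap(A\times(Y,(1+\gamma)Y])\big)\le(1+\gamma)\varrho\,|A|\,\gamma Y \tag{3.4}$$

for all $Y\ge Y_0$ and all intervals $A\subset[1/2,3/2]$ of length $\gamma(1+2\gamma)$.

For a given $\xi$, only countably many $r$ give $V(u_r\xi)$ a vector with $a=1$ and $y>0$. By Lemma 3.1(i), there is almost surely no such vector. We can therefore choose $\epsilon_0\le\gamma^2/2$ so that $[1-\epsilon_0,1+\epsilon_0]\times(0,Y_0]$ contains no vector with probability at least $1-\gamma/2$. Let $G$ be the intersection of the two events.

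Let $Y\ge Y_0$, $Q=B\times(Y,(1+\gamma)Y]$ and $r_0=\gamma/Y$. By Lemma 3.1(i),

$$\int_G\#(V(\xi)\cap Q)\,d\mu^0=\int d\mu^0\;\frac1{r_0}\int_0^{r_0}1_G(u_r\xi)\,\#\{v\in V(\xi):u_rv\in Q\}\,dr .$$

Fix $\xi$. The inner integral vanishes unless $u_{r_1}\xi\in G$ for some $r_1\in[0,r_0]$. If a vector $v$ contributes, the abscissa of $u_{r_1}v$ lies in

$$B+(1+\gamma)Y\,[r_1-r_0,\,r_1].$$

This is a subinterval of $[1/2,3/2]$ of length at most $\gamma(1+2\gamma)$. So Eq. (3.4), applied to $u_{r_1}\xi$, bounds the number of contributing vectors. Each of them contributes at most $|B|/(Yr_0)=|B|/\gamma$.

The result is at most $(1+\gamma)^3\varrho|B|\,\gamma Y$. Summing over $Y=Y_0(1+\gamma)^i<L$ proves (ii). □

**Proposition 3.4.** *Let $I\subset[0,\infty)$ be a bounded interval, and let $\mathcal N=\#\{1\le j\le n:\ ne_j\in I\}$. Then*

$$\limsup_{n\to\infty}m(\mathcal N=0)\le\frac1{1+|I|},\qquad\limsup_{n\to\infty}m(\mathcal N\ge2)\le\frac{|I|^2}2 .$$

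*Proof.* Write $T^jx=(a_j,\xi_j)$. Let $\mathcal N^*$ count only those $j$ for which also $\xi_j\in G$. By Eq. (3.2), for large $n$,

$$\langle\mathcal N\rangle=|I|,\qquad\langle\mathcal N-\mathcal N^*\rangle\le\gamma|I| .$$

Fix $i$ and condition on $a_i$, with $ne_i\in I$. The conditional law of $\xi_i$ is $\mu^0$. An index $j\in(i,n]$ with $ne_j\in I$ gives a vector of $V(\xi_i)$ with abscissa $a_j/a_i$. This abscissa lies in an interval determined by $a_i$, of length $(1+O(1/n))|I|/(2n)$ and within $O(1/n)$ of $1$.

Among the vectors of $V(\xi_i)$ with positive slope and abscissa in $(0,1/a_i]\supset(0,1]$, this one is among the first $n-i$. If $\xi_i\in G$, Lemma 3.3(i) therefore bounds its ordinate by $((1+\gamma)\Delta(n-i)+K_0)/a_i$.

Apply Lemma 3.3(ii) and sum over $i$. Since $\varrho\Delta=2$,

$$\langle\mathcal N^*(\mathcal N^*-1)\rangle\le2\sum_{i=1}^n\frac{|I|}n\,(1+\gamma)^5\varrho\,\frac{|I|}{2n}\,\Delta(n-i)+o(1)=(1+\gamma)^5|I|^2+o(1).$$

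Now use

$$m(\mathcal N\ge1)\ge\frac{\langle\mathcal N^*\rangle^2}{\langle\mathcal N^{*2}\rangle},\qquad m(\mathcal N\ge2)\le\tfrac12\langle\mathcal N^*(\mathcal N^*-1)\rangle+\gamma|I|,$$

and let $\gamma\to0$. □

**Corollary 3.5.** *Let $\psi:\mathbb Z\to[0,1]$ satisfy $\sum_{|h|\le H}\psi(h)=o(H)$. Then*

$$\lim_{M\to\infty}\limsup_{n\to\infty}\sum_h\widehat S_{n,M/n}(h)\,\psi(h)=0 .$$

*Proof.* Fix $K$, and call a spacing long if $w_\ell>K/M$. If $\eta$ lies in a long spacing, one of the two open intervals of length $K/(2n)$ adjacent to $\eta$ lies in $[0,M/n]$ and contains no level. By Proposition 3.4 and Fatou's lemma, the mean total weight of the long spacings has upper limit at most $4/K$.

Also, $\mathcal N_n(M/n)\le KM$ outside an event of probability at most $1/K$. By Eq. (2.2), the upper limit in $n$ is thus at most

$$\frac5K+\frac KM\sum_{|h|\le KM}\psi(h).$$

Let $M\to\infty$ and then $K\to\infty$. □

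### 3.3 Proof of Theorem 2.3

*Weak mixing.*—Let $f\circ T=zf$ with $f\ne0$. By ergodicity we may take $|f|=1$. Lemma 3.2 with $f_0=\bar f$, $f_1=f$ and $\eta=1/(2n)$ gives $\langle z^{\mathcal N_n(\eta)}\rangle\to1$. By Proposition 3.4,

$$\liminf_{n\to\infty} m(\mathcal N_n(\eta)=1)\ge\tfrac13-\tfrac18>0 .$$

Hence $z=1$, and $T$ is weakly mixing.

*Averaging over the threshold.*—Let $k\ge1$ and assume mixing of order $k-1$, which is vacuous for $k=1$. It suffices to treat real $f_i$ with $|f_i|\le1$ and $\langle f_k\rangle=0$. Let $J$ be the correlation in Definition 2.1 along a sequence of times with diverging gaps. Put $n=n_k$, fix $M$, and let $\epsilon=M/n$.

Average Lemma 3.2 over $\eta\in[0,\epsilon]$. The factor $f_0(x)$ does not depend on $\eta$, so the Cauchy–Schwarz inequality gives

$$J^2\le\langle Y^2\rangle+o(1),\qquad Y(x)=\frac1\epsilon\int_0^\epsilon\prod_{i=1}^kf_i\big(T^{n_i+\mathcal N_{n_i}(\eta)}x\big)\,d\eta. \tag{3.5}$$

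*Decoupling.*—Fix $t,t'\in[0,M]$ and integer vectors $r,r'$. Let $E$ be the event that $\mathcal N_{n_i}(t/n)=r_i$ and $\mathcal N_{n_i}(t'/n)=r_i'$ for all $i\ge1$. Put

$$F_i=(f_i\circ T^{r_i})(f_i\circ T^{r_i'}),\qquad\Psi=\prod_{i=1}^kF_i\circ T^{n_i},\qquad p=\prod_{i=1}^k\langle F_i\rangle .$$

We claim that

$$\langle1_E\Psi\rangle-p\,m(E)\to0. \tag{3.6}$$

Replacing $x$ by $T^jx$ changes the counts only if one of at most $(k+1)j$ specified exit levels is below $\epsilon$. Hence $m(E\triangle T^{-j}E)\to0$ for fixed $j$. For fixed $H$, we may therefore replace $\Psi$ in Eq. (3.6) by $\Psi_H=H^{-1}\sum_{0\le j<H}\Psi\circ T^j$.

By mixing of order $k-1$,

$$\langle(\Psi_H-p)^2\rangle\to\frac1{H^2}\sum_{0\le j,j'<H}\ \prod_{i=1}^k\Gamma_{F_i}(j-j')-p^2 .$$

The right side tends to zero as $H\to\infty$, because weak mixing makes $T\times\dots\times T$ ergodic. This proves Eq. (3.6).

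*Conclusion.*—Sum Eq. (3.6) over $r,r'$. The sums can be truncated uniformly, since every count is at most $\mathcal N_n(\epsilon)$, whose mean is $M$. Then integrate over $t,t'$ by dominated convergence. We have $|p|\le|\Gamma_{f_k}(r_k-r_k')|$, so Eq. (2.2) yields

$$J^2\le\sum_h\widehat S_{n,M/n}(h)\,|\Gamma_{f_k}(h)|+o(1).$$

By weak mixing, $\psi=|\Gamma_{f_k}|$ satisfies the hypothesis of Corollary 3.5. Letting $M\to\infty$ gives $J\to0$ and completes the induction.

Finally, a mixing map of a nonatomic space is not rigid, since $m(E\cap T^{-n}E)\to m(E)^2<m(E)$ whenever $0<m(E)<1$. □

## 4. Power spectrum of exit levels for the BCZ map

From now on, $V(\Lambda)$ is the set of primitive vectors of a unimodular lattice $\Lambda$. Thus $\varrho=6/\pi^2$ and $\Delta=\pi^2/3$. By Lemma 3.1(i), $\mu^0$ is the law of $u_r\mathbb Z^2$ with $r$ uniform on $[0,1)$.

All return times are at least $1$. Therefore $(x,s)\mapsto h_sx$ is injective on $\Omega\times[0,1)$, and

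$$\int_0^1\langle F(h_sx)\rangle\,ds\le\Delta\int F\,d\mu\qquad(F\ge0). \tag{4.1}$$

We need two estimates of a standard kind, proved in Appendices A and B.

**Lemma 4.1 (Ergodic averages).** *There is $c_0\in(0,1)$ with the following property. Let $\|f\|_{\rm Lip},\|g\|_{\rm Lip}\le1$, $d\ge0$ and $F=f\cdot g\circ T^d$. Then, for all integers $H\ge1$,*

$$\Big\langle\Big|\frac1H\sum_{0\le j<H}F\circ T^j-\langle F\rangle\Big|\Big\rangle\le C(d+1)H^{-c_0},\qquad m(\sigma_H>2\Delta H)\le CH^{-c_0}.$$

**Lemma 4.2 (Gap probability).** *For $n\ge2$ and every interval $I\subset[0,1/2]$,*

$$m(e_1,\dots,e_n\notin I)\le C\Big(\frac1{n|I|}+\frac{\log n}n\Big).$$

### 4.1 Proof of Theorem 2.4

Put $M=n\epsilon$. In the coordinates of Eq. (1.1), $\phi_\lambda(a,b)=(a,b)/\lambda$ whenever $a,b\le\lambda$. Also $m(b>\lambda)=\eta$. The $L^1$ terms in Lemma 3.2 are therefore $O(\eta)$. As in Eq. (3.5),

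$$\langle g\cdot f\circ T^n\rangle^2\le\langle Y^2\rangle+O(M/\sqrt n),\qquad Y=\sum_\ell w_\ell\,f\circ T^{n+\ell}.$$

The weights at $x$ and at $T^jx$ agree outside an event of probability at most $2j\epsilon$. With $H=\lceil\sqrt n\rceil$, invariance of $m$ gives

$$\langle Y^2\rangle=\Big\langle\sum_{\ell,\ell'}w_\ell w_{\ell'}\,\frac1H\sum_{0\le j<H}(f\circ T^{n+\ell+j})(f\circ T^{n+\ell'+j})\Big\rangle+O(M/\sqrt n).$$

Replace the inner average by $\Gamma_f(\ell-\ell')$. Terms with $\max(\ell,\ell')>M^2$ have mean total weight at most $m(\mathcal N_n(\epsilon)>M^2)\le1/M$. There are $O(M^4)$ other terms, and Lemma 4.1 bounds the error in each by $CM^2n^{-c_0/2}$.

With $c_1=c_0/14$, all errors are $O(1/M)$. The main term is $\sum_h\widehat S_{n,\epsilon}(h)\Gamma_f(h)=\int S_{n,\epsilon}\,d\nu_f$. □

### 4.2 Decay of the power spectrum away from zero frequency

**Proposition 4.3.** *Let $N$ be large, $\epsilon=N^{c_1-1}$ and $K=\lceil e^{\sqrt{\log N}}\rceil$. For $1/K\le|\omega|\le\pi$,*

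$$\frac1N\sum_{N\le n<2N}S_{n,\epsilon}(\omega)\le Ce^{-c\sqrt{\log N}}. \tag{4.2}$$

*Proof. Passage to a random lattice.*—Put $P=4\Delta N$. For a lattice $\Lambda$, define

$$W(\Lambda,L)=\frac1\epsilon\int_0^\epsilon z^{\#\{v\in V(\Lambda):\ \sqrt{1-\eta}<a\le1,\ 0<y\le La\}}\,d\eta .$$

Let $x\in\Omega$ and $0\le s<1$. The expression in Eq. (2.1) equals $W(h_sx,L)$ for every $L\in[\sigma_n-s,\sigma_n-s+1)$. These intervals are disjoint. For $n<2N$, they lie in $(0,P]$ unless $\sigma_{2N}>P$. By Lemma 4.1 and Eq. (4.1), the left side of Eq. (4.2) is at most

$$CN^{-c_0}+\frac CP\int d\mu\int_0^P|W(\Lambda,L)|^2\,dL .$$

Replace the condition $y\le La$ by $y\le L$. This matters only if a vector lies in a region of area at most $P\epsilon^2$, so it costs $O(N^{2c_1-1})$.

Next apply $\operatorname{diag}(P,1/P)$, which preserves $\mu$, and substitute $t=P\sqrt{1-\eta}$. Then $d\eta/\epsilon=(1+O(\epsilon))|dt|/\tau$, where $\tau=P(1-\sqrt{1-\epsilon})\asymp N^{c_1}$. For $t\in\mathbb R$ and $0<y\le1$, put

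$$\mathsf n(t,y)=\#\big(V(\Lambda)\cap((t,P]\times(0,y])\big),\qquad\chi(t,y)=z^{\mathsf n(t,y)}\,1_{[P-\tau,P]}(t).$$

It remains to bound the $\mu$-average of

$$\mathcal E(\Lambda)=\int_0^1\Big|\frac1\tau\int\chi(t,y)\,dt\Big|^2dy .$$

Call $\Lambda$ *admissible* if every nonzero $(t,y)\in\Lambda$ with $|t|\le\tau$ satisfies

$$|y|\max(1,|t|)>1/K. \tag{4.3}$$

If this fails, it fails for a primitive vector. The excluded region has area $4(1+\log\tau)/K$, which bounds the probability of inadmissibility. We now fix an admissible lattice.

*A strip with separated ordinates.*—Let $D\ge1$ be an integer with $K^7D\le\tau$. Among the nonzero lattice vectors with $|t|\le2K^6D$, choose $v_1=(t_1,y_1)$ with $|y_1|$ minimal. It is primitive, since $y_1\ne0$. Minkowski's theorem gives $|y_1|\le1/(2K^6D)$, and then Eq. (4.3) gives $|t_1|>2K^5D$. Put

$$\beta=|t_1|/2\in[K^5D,\,K^6D].$$

A nonzero lattice vector $(t,y)$ with $|t|\le\beta$ is not a multiple of $v_1$. Hence $1\le|t_1y-ty_1|\le3\beta|y|$. So in every vertical strip of width $\beta$, the ordinates of distinct lattice points differ by at least $1/(3\beta)$.

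*Primitive points in the strip.*—Put $\delta=1/(K^2D)$ and $\mathcal A=\beta\delta\in[K^3,K^4]$. We claim that every rectangle $(t,t+\beta]\times J$ with $|t|\le P$, $J\subset(0,1]$ and $|J|=\delta$ contains at least $\mathcal A/2$ primitive points.

Apply $\operatorname{diag}(1/U,U)$ with $U=\sqrt{\beta/\delta}\in[1,\tau]$. The rectangle becomes a square. By Eq. (4.3), the new lattice has no nonzero vector of length at most $1/K$. It therefore has a reduced basis with lengths at most $2K$.

In that basis, the square is a parallelogram of area $\mathcal A$. Its diameter is at most $d=4K\sqrt{\mathcal A}$, and its coordinates are at most $N^2$ in modulus. It contains $\mathcal A+O(d)$ integer points. We count the nonprimitive ones as follows.

- A prime $p\le d$ divides $\mathcal A/p^2+O(d/p)$ of the points.
- In a row with nonzero index $q$, each prime $p>d$ dividing $q$ divides at most one point. There are $O(\log N)$ such primes and $O(d)$ rows.
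- The row with index zero has $O(d)$ points.

Since $\sum_pp^{-2}<0.46$, at least $0.54\mathcal A-O(d\log N)$ points are primitive. The claim follows from $d/\mathcal A\le4K^{-1/2}$.

*Cancellation on a short interval.*—Let $\rho(y)$ count the primitive points in $(t,t+\beta]\times(0,y]$. As in Eq. (2.1), $\int_Jz^{\rho(y)}dy$ is a sum of spacings multiplied by consecutive powers of $z$.

At least $\mathcal A/2-1$ complete spacings lie in $J$, each of length at least $1/(3\beta)$. Split off this length from each of them. The parts split off form a geometric sum, of modulus at most $\pi K/(3\beta)$. For large $N$, therefore,

$$\Big|\int_Jz^{\rho(y)}dy\Big|\le\delta-\frac{\mathcal A/2-1}{3\beta}+\frac{\pi K}{3\beta}\le\frac78\,\delta. \tag{4.4}$$

*Contraction between scales.*—Put

$$Z_D(t,y)=\frac1D\int_t^{t+D}\chi(t',y)\,dt',\qquad\|F\|^2=\frac1\tau\int_{\mathbb R}\int_0^1|F|^2\,dy\,dt .$$

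Thus $\|Z_D\|\le\|\chi\|=1$. Write $Z_D(t,y)=z^{\mathsf n(t,y)}B_t(y)$. The step function $B_t$ jumps only at ordinates of lattice points with abscissa in $(t,t+D]$. By Eq. (4.3), it has at most $KD+1$ jumps in $(0,1]$. For $t+\beta\le P$,

$$Z_D(t,y)\overline{Z_D(t+\beta,y)}=B_t(y)\overline{B_{t+\beta}(y)}\,z^{\rho(y)} .$$

The left side vanishes unless $P-\tau-D\le t\le P-\beta$.

Divide $(0,1]$ into intervals of length $\delta$. Those containing a jump of $B_t$ or $B_{t+\beta}$ have total length at most $4/K$. Apply Eq. (4.4) on each of the others, integrate over $t$, and use the Cauchy–Schwarz inequality. The inner product of $Z_D$ with its translate by $\beta$ then has modulus at most $\frac78\|Z_D\|^2+8/K$. The mean $Z'$ of these two functions satisfies

$$\|Z'\|^2\le\tfrac{15}{16}\|Z_D\|^2+4/K .$$

Now $Z'$ is an average of translates of $\chi$ by at most $\beta+D$. Its moving average of length $K^7D$ thus differs from $Z_{K^7D}$ in norm by at most $2(\beta+D)/(K^7D)\le4/K$. Moving averages are contractions, so

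$$\|Z_{K^7D}\|\le(15/16)^{1/2}\|Z_D\|+CK^{-1/2}.$$

*Iteration.*—Start from $D=1$ and apply this bound $\lfloor\log\tau/(7\log K)\rfloor\ge c\sqrt{\log N}$ times. We reach $D\le\tau$ with $\|Z_D\|\le Ce^{-c\sqrt{\log N}}$.

The functions $Z_D$ and $\chi$ have the same integral in $t$, and $Z_D$ is supported on a $t$-interval of length at most $2\tau$. Hence $\mathcal E(\Lambda)\le2\|Z_D\|^2$, which proves Eq. (4.2). □

### 4.3 Proof of Theorem 2.5

We may assume that $\langle f\rangle=0$, that both Lipschitz norms are at most $1$, and that $n$ is large. The master inequality is used twice.

*Decay on average.*—Lemma 4.1 with $F=f$ and $H=K$ gives

$$\nu_f([-1/K,1/K])\le C\Big\langle\Big(\frac1K\sum_{0\le j<K}f\circ T^j\Big)^2\Big\rangle\le CK^{-c_0}.$$

Average Eq. (2.3), with $g=f$ and $\epsilon=N^{c_1-1}$, over $N\le n<2N$. Use $S_{n,\epsilon}\le1$ for $|\omega|<1/K$, and Proposition 4.3 elsewhere. We obtain

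$$\frac1N\sum_{N\le n<2N}\Gamma_f(n)^2\le Ce^{-c\sqrt{\log N}} .$$

The Cauchy–Schwarz inequality and summation over dyadic blocks give, for some $c_2>0$,

$$\sum_{|h|\le H}|\Gamma_f(h)|\le CHe^{-c_2\sqrt{\log H}}. \tag{4.5}$$

*Decay at every time.*—Put $M=n^{c_1}$ and $\epsilon=M/n$. Since $S_{n,\epsilon}\ge0$, Eq. (2.2) and Lemma 4.2 give

$$\widehat S_{n,\epsilon}(h)\le\widehat S_{n,\epsilon}(0)\le\frac{C\log M}M .$$

Moreover, $\sum_{|h|>H}\widehat S_{n,\epsilon}(h)\le m(\mathcal N_n(\epsilon)>H)\le M/H$. By Eqs. (2.3) and (4.5),

$$\langle g\cdot f\circ T^n\rangle^2\le C\,\frac{H\log M}M\,e^{-c_2\sqrt{\log H}}+\frac MH+\frac CM .$$

The choice $H=Me^{(c_2/2)\sqrt{\log M}}$ completes the proof. □

## 5. Correlations of unbounded observables

### 5.1 Joint tails

**Lemma 5.1.** *For all $n\ge1$ and $0<\alpha\le1$, one has $m(a_0\le\alpha,\ a_n\le\alpha)\le C\alpha^3$.*

*Proof.* We may assume that $\alpha$ is small.

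*Separation of visits.*—Let $v,v'$ be consecutive in slope among the primitive vectors with abscissa in $(0,\alpha]$. The triangle with vertices $0,v,v'$ contains no other lattice point, so $v,v'$ is a basis.

For coprime $1\le i,j\le1/(2\alpha)$, the vector $iv+jv'$ is primitive, has abscissa at most $1$, and has intermediate slope. Consecutive visits of a $T$-orbit to $\Omega_\alpha$ are therefore at least $2H$ steps apart, for an integer $H\ge c\alpha^{-2}$.

We may thus assume $n\ge2H$. Put $\eta=1/(\alpha n)$, so that $\eta\le1/2$.

*No exit level below $\eta$.*—Let $E_0=\{a_0\le\alpha,\ \mathcal N_n(\eta)=0\}$. The sets $T^jE_0$, $0\le j<H$, are disjoint and lie in $\{\mathcal N_{n-H}(\eta)=0\}$. By Lemma 4.2, that event has probability at most $C\alpha$. Hence $m(E_0)\le C\alpha^3$.

*Some exit level below $\eta$.*—Let $E_1=\{a_0\le\alpha,\ a_n\le\alpha,\ \mathcal N_n(\eta)\ge1\}$. Integrating Lemma 3.1(ii) over $\lambda^2\in[1/4,1]$ gives

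$$m(E_1)\le C\,\big\langle\,\big|\{\lambda^2\in[1/4,1]:\ x\in\phi_\lambda^{-1}E_1\}\big|\,\big\rangle .$$

Only points with $a_0\le\alpha$ contribute, and they have measure $\alpha^2$. Suppose that $x\in\phi_\lambda^{-1}E_1$, and write $T_\lambda^nx=T^px$. Then $a_p\le\alpha$, and exactly $n$ of $a_1,\dots,a_p$ are at most $\lambda$.

Let $a_*$ be the $n$-th smallest of these $p$ numbers. The last condition in $E_1$ forces $a_*^2\le\lambda^2<a_*^2+\eta$. For a given $x$, each value of $p$ thus contributes at most $\eta$.

Furthermore, $p$ is one of the first $n$ returns of $x$ to $\Omega_{1/2}$. It corresponds to a return of $\phi_{1/2}x$ to $\Omega_{2\alpha}$ within $n$ steps. By the separation of visits, there are at most $C\alpha^2n$ such values. Therefore $m(E_1)\le C\alpha^2\cdot\alpha^2n\cdot\eta=C\alpha^3$. □

### 5.2 Proof of Theorem 2.6

For $\alpha\le\alpha'$, Lemma 5.1 gives

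$$m(a_0\le\alpha,\ a_n\le\alpha')\le\min(\alpha^2,\,C\alpha'^3)\le C(\alpha\alpha')^{6/5}.$$

The same bound holds with $a_0$ and $a_n$ exchanged. Summing over dyadic $\alpha,\alpha'$ shows that $1/(a_0a_n)$ is bounded in $L^p(m)$, uniformly in $n\ge1$, for $1<p<6/5$.

Since $a_0+a_1>1$, we have $R\le1/a_0+1/a_1$. Also $\kappa\le2/a_1$. The products $R\cdot R\circ T^n$ and $\kappa\cdot\kappa\circ T^n$, $n\ge2$, are therefore uniformly integrable.

By Theorem 2.3, each product converges in distribution to the product of two independent copies. The means converge to $\langle R\rangle^2=\pi^4/9$ and $\langle\kappa\rangle^2=9$. □

## Appendix A. Ergodic averages: Proof of Lemma 4.1

We use the following standard consequence of the spectral gap of $X=SL_2(\mathbb R)/SL_2(\mathbb Z)$ [17]. Let $r_\theta$ be the rotation by $\theta$, and $\partial_\theta$ its generator. There is $\varkappa\in(0,1)$ such that every real $\Psi$ with mean zero and $\Psi,\partial_\theta\Psi\in L^2(\mu)$ satisfies

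$$\Big|\int\Psi\cdot\Psi\circ h_s\,d\mu\Big|\le C(1+|s|)^{-\varkappa}\big(\|\Psi\|_2+\|\partial_\theta\Psi\|_2\big)^2. \tag{A.1}$$

Define $\Psi(h_sx)=F(x)$ for $x\in\Omega$ and $0\le s<1$, and put $\Psi=0$ elsewhere. Then $\int\Psi\,d\mu=\langle F\rangle/\Delta$. For $0<\theta\le1$, put $Y=\theta^{-1/3}$ and consider the triangles

$$D_0=\{0<a\le1,\ -1<\sigma\le0\},\qquad D_1=\{0<a\le1,\ 0<\sigma\le Y\}.$$

The function $\Psi$ vanishes unless $D_0$ contains a primitive vector. The event that it does while $D_1$ contains fewer than $d+1$ has probability at most $m(\sigma_{d+1}>Y)/\Delta\le(d+1)/Y$. In the remaining case, $\Psi$ is a Lipschitz function of at most four abscissae of vectors in these triangles.

Rotation by $\theta$ preserves angular order and moves the relevant vectors by at most $2Y\theta$. A vector crosses the boundary of a triangle with probability $O(Y^2\theta)$. Hence

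$$\|\Psi\circ r_\theta-\Psi\|_1\le C(d+1)\theta^{1/3}.$$

Apply Eq. (A.1) to $\delta^{-1}\int_0^\delta\Psi\circ r_\theta\,d\theta$ minus its mean. The derivative of this function has norm at most $2/\delta$. This gives

$$\Big\|\frac1L\int_0^L\Psi\circ h_s\,ds-\frac{\langle F\rangle}\Delta\Big\|_1\le C(d+1)\delta^{1/3}+C\delta^{-1}L^{-\varkappa/2}.$$

Take $\delta=L^{-\varkappa/4}$ and $c_0=\varkappa/12$. By Eq. (4.1),

$$\Big\langle\Big|\sum_{j\ge0:\ \sigma_j\le L}F\circ T^j-\frac L\Delta\langle F\rangle\Big|\Big\rangle\le C(d+1)L^{1-c_0}.$$

The case $F=1$ controls the number of terms in the sum. Taking $L=\Delta H$ then proves the first assertion. Taking $F=1$ and $L=2\Delta H$ proves the second. □

## Appendix B. Gap probability: Proof of Lemma 4.2

This is a second moment argument of the kind used by Schmidt and by Athreya and Margulis [18]. Let

$$\mathcal D=\{(a,y):\ a>0,\ 1-a^2\in I,\ 0<\sigma\le n-1\},\qquad|\mathcal D|=(n-1)|I|/2 .$$

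Since $\sigma_n\ge n$, Eq. (4.1) bounds the probability in the lemma by $\Delta\,\mu(V\cap\mathcal D=\emptyset)$.

Under $\mu^0$, the primitive vectors with positive ordinate lie on the lines $y=q\in\mathbb N$. Their mean density on such a line is $\varphi(q)/q$, where $\varphi$ is Euler's function. Recall that

$$\sum_{q\le Y}\varphi(q)/q=\varrho Y+O(\log(2+Y)).$$

For $v\in\mathcal D$, let $\mathcal D_v$ be the part of $\mathcal D$ with slope greater than that of $v$. The set $k_v^{-1}\mathcal D_v$ lies in $0<y\le n$. Its horizontal sections have lengths that are nonincreasing in $y$ and at most $|I|$. By partial summation, its mean number of points under $\mu^0$ is at most $\varrho|\mathcal D_v|+C|I|\log n$.

Since $2\int_{\mathcal D}|\mathcal D_v|\,dv=|\mathcal D|^2$, Eq. (3.1) yields

$$\operatorname{var}_\mu\#(V\cap\mathcal D)\le C|\mathcal D|\,(1+|I|\log n).$$

The mean is $\varrho|\mathcal D|$, and Chebyshev's inequality completes the proof. □
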